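\documentclass[12pt]{amsart}

\usepackage{amsfonts,amsmath,amssymb}

\newcommand{\diam}{\operatorname{diam}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ric}{\operatorname{Ric}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]

\numberwithin{equation}{section}

\begin{document}

\title[Uniform collapsing of Ricci-flat K\"ahler metrics]{Uniform collapsing of Ricci-flat K\"ahler metrics on Calabi-Yau fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a collapsing estimate for fibred Calabi-Yau manifolds whose constants depend only on the dimension. Let $X\rightarrow Y$ be an equidimensional fibration of a projective Calabi-Yau $n$-fold, and let $A$ be any real ample class. Suppose that, outside a set of measure $\epsilon$, the Ricci-flat fibres have diameter at most $\epsilon$ times the diameter and the curvature scale of the base. Then the Ricci-flat metric in $A$ lies within relative Gromov-Hausdorff distance $C(n)\epsilon^{1/(8n+2)}$ of the twisted K\"ahler-Einstein metric on $Y$ in the normalized Deligne class of $A$. The complex structure, the topology, the singular fibres and the K\"ahler class may all degenerate together, and the base may itself collapse. We obtain the same estimate for all K\"ahler classes on hyperk\"ahler Lagrangian fibrations over projective space, and for arbitrary fibrations of K\"ahler Calabi-Yau manifolds under a numerical condition. On a fixed manifold, we identify the limit along any sequence of ample classes that shrinks the fibres and whose Deligne classes have an ample or zero limit.
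\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a Calabi-Yau manifold, that is, a compact K\"ahler manifold with $c_1(X)=0$ in real cohomology, and let $n=\dim_{\mathbb C}X$. By Yau's theorem \cite{Y}, each K\"ahler class $A$ contains a unique Ricci-flat metric $\omega_A$. A basic problem is to describe how these metrics degenerate when both $A$ and $X$ vary. In this paper we study the degenerations in which the fibres of a holomorphic map shrink.

A \emph{fibration} will be a surjective holomorphic map
$$\Phi: X\rightarrow Y$$
with connected fibres onto a normal compact K\"ahler space of dimension $0<\kappa<n$. We put $m=n-\kappa$. Let $Y^\circ$ be the set of smooth points of $Y$ that are regular values of $\Phi$, and let $X^\circ=\Phi^{-1}(Y^\circ)$. The probability measures
$$\mu=\omega_A^n/A^n, \qquad \mu_Y=\Phi_*\mu$$
do not depend on $A$. Each K\"ahler class $\beta$ on $Y$ contains a unique positive current $\omega_\beta$ with bounded potentials such that
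\begin{equation}\label{twke}
\omega_\beta^\kappa=\beta^\kappa\,\mu_Y .
\end{equation}
On $Y^\circ$ it is a smooth K\"ahler metric whose Ricci form is the Weil-Petersson form of the fibres \cite{ST, EGZ, To1}; see also \cite{To2}. This is the twisted K\"ahler-Einstein metric of Song-Tian. We write $(Z_\beta,d_\beta)$ for the metric completion of $(Y^\circ,\omega_\beta)$.

Much is known when $X$ and $\Phi$ are fixed and the class moves along a segment
\begin{equation}\label{segment}
A_t=\Phi^*\beta+tA_0,\qquad t\rightarrow 0^+ .
\end{equation}
Gross-Wilson \cite{GW} treated generic elliptic K3 surfaces by gluing. In general, $\omega_{A_t}$ converges to $\Phi^*\omega_\beta$ weakly \cite{To1}, locally uniformly on $X^\circ$ \cite{TWY}, and locally smoothly on $X^\circ$ \cite{GTZ, HT}. In the projective case, Song-Tian-Zhang \cite{STZ} showed that $(X,\omega_{A_t})$ converges to $Z_\beta$ in the Gromov-Hausdorff topology, and Sz\'ekelyhidi \cite{Sz} showed that $Z_\beta$ is homeomorphic to $Y$. The corresponding convergence theorem for the K\"ahler-Ricci flow is due to Lee-Tosatti-Zhang \cite{LTZ}; see also \cite{FL}.

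These results concern one manifold at a time. Their estimates depend on a reference metric on $X$, on the singular fibres and on the direction $A_0$. Odaka-Oshima \cite{OO} obtained uniform versions for families of elliptic K3 surfaces by following this dependence. Even on a fixed manifold the direction matters. Filip-Tosatti \cite{FT} found sequences of K\"ahler classes on an elliptic K3 surface with the same limit, whose Ricci-flat metrics have different weak limits. Moreover, locally uniform convergence can fail along such sequences (see \cite[Section 3.1]{To2}).

Our aim is an a priori estimate that holds for all Calabi-Yau manifolds of a given dimension and for all classes at once. There is then no limiting class, and $\beta$ has to be recovered from $A$. For $y\in Y^\circ$, let $\theta_y$ be the Ricci-flat metric on the fibre $X_y$ in the class $A|_{X_y}$, and put
$$\delta_A(y)=\diam(X_y,\theta_y),\qquad V=A^m\cdot X_y .$$
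When $X$ and $Y$ are projective, $\Phi$ is equidimensional and $A$ is a real ample class, we define the \emph{Deligne class} of $A$ by
\begin{equation}\label{deligne}
\beta(A)=\frac{\Phi_*(A^{m+1})}{(m+1)V}.
\end{equation}
It is ample (Lemma \ref{ample}). We measure the curvature of the base by the Fujita invariant
$$a(\beta)=\inf\{a>0 ~|~ K_Y+a\beta \textnormal{ is $\mathbb R$-linearly equivalent to an effective divisor}\},$$
which scales like the inverse square of a length. Our main result is the following.

\begin{theorem}\label{main1}
There are $\epsilon_0=\epsilon_0(n)>0$ and $C=C(n)$ with the following property. Let $\Phi:X\rightarrow Y$ be an equidimensional fibration of a projective Calabi-Yau $n$-fold over a projective variety. Let $A$ be a real ample class on $X$ and let $\beta=\beta(A)$. Suppose that $0<\epsilon\leq\epsilon_0$, $\delta>0$ and $D\geq \diam Z_\beta$ satisfy
\begin{equation}\label{hyp1}
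\mu_Y(\{\delta_A>\delta\})\leq\epsilon,\qquad \delta\leq\epsilon D,\qquad \delta^2a(\beta)\leq\epsilon^2 .
\end{equation}
Then, with $d_A$ the distance function of $\omega_A$,
\begin{equation}\label{concl1}
\iint_{X\times X}\big|d_A(x,x')-d_\beta(\Phi(x),\Phi(x'))\big|\,d\mu(x)\,d\mu(x')\leq C\epsilon^{1/2}D
\end{equation}
and
\begin{equation}\label{concl2}
d_{GH}\big((X,\omega_A),Z_\beta\big)\leq C\epsilon^{\frac{1}{8n+2}}D .
\end{equation}
\end{theorem}

The hypothesis (\ref{hyp1}) involves only the base and the smooth fibres. Nothing is assumed about $\omega_A$, the Betti numbers of $X$, the singularities of $Y$ or the discriminant, and the volume of $Z_\beta$ may be arbitrarily small compared with $D^{2\kappa}$. The general fibre may also be close to a large complex structure limit. For example, if $X_y=\mathbb C/(\mathbb Z+\tau\mathbb Z)$ with $\tau$ in the standard fundamental domain, then $\delta_A(y)^2$ is comparable to $V\operatorname{Im}\tau$, and only this product has to be small. Thus Theorem \ref{main1} applies to sequences of unrelated manifolds.

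\begin{corollary}\label{cor1}
Let $\Phi_i:X_i\rightarrow Y_i$ and $A_i$ be any sequence of fibrations and classes as in Theorem \ref{main1}, with $\dim X_i=n$. Let $\beta_i=\beta(A_i)$, and normalize so that $\diam Z_{\beta_i}=1$. If $(1+a(\beta_i))\,\delta_{A_i}^2\rightarrow 0$ in $\mu_{Y_i}$-measure, then
$$d_{GH}\big((X_i,\omega_{A_i}),Z_{\beta_i}\big)\rightarrow 0 .$$
\end{corollary}

On a fixed manifold we can now leave the segment (\ref{segment}). In the next theorem the classes $A_i$ need not converge, or even be bounded.

\begin{theorem}\label{main2}
Let $\Phi:X\rightarrow Y$ be as in Theorem \ref{main1}, and let $A_i$ be real ample classes whose restrictions to a smooth fibre tend to $0$. Then the following hold in the Gromov-Hausdorff topology.
\begin{enumerate}
\item If $\beta(A_i)$ converges to an ample class $\beta$, then $(X,\omega_{A_i})$ converges to $Z_\beta$.
\item If $\beta(A_i)\rightarrow 0$, then $(X,\omega_{A_i})$ converges to a point.
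\item Suppose that $Y$ has Picard number one, and write $\beta(A_i)=b_iH$ with $H$ ample. Then $(X,\omega_{A_i})$ converges to a compact metric space if and only if $b_i$ converges to some $b\in[0,\infty)$. The limit is $(Z_H,\sqrt b\,d_H)$.
\end{enumerate}
\end{theorem}

So the limit space is governed by $\lim\beta(A_i)$ rather than by $\lim A_i$. In the example of \cite{FT}, $T$ is a fibrewise translation of infinite order, and $A_i=i^{-2}(T^i)^*A_0$ tends to a nonzero class pulled back from the base, while $\beta(A_i)=i^{-2}\beta(A_0)\rightarrow0$.

Theorem \ref{main1} rests on an analytic statement that needs neither projectivity nor equidimensionality. For K\"ahler classes $A$ on $X$ and $\beta$ on $Y$, we put
\begin{equation}\label{poly}
P(s)=P_{A,\beta}(s)=\frac{(A+s\Phi^*\beta)^n}{\binom nm V\beta^\kappa},\qquad S(\beta)=\frac{-K_Y\cdot\beta^{\kappa-1}}{\beta^\kappa}.
\end{equation}
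The number $K_Y\cdot\beta^{\kappa-1}$ is computed on any resolution of $Y$. The polynomial $P$ is monic of degree $\kappa$, and it equals $(1+s)^\kappa$ for a product class whose base component is $\beta$.

\begin{theorem}\label{main3}
There are $\epsilon_0=\epsilon_0(n)>0$ and $C=C(n)$ with the following property. Let $\Phi:X\rightarrow Y$ be any fibration of a Calabi-Yau $n$-fold, and let $A$ and $\beta$ be K\"ahler classes on $X$ and $Y$. Suppose that $0<\epsilon\leq\epsilon_0$, $\delta>0$, $D\geq\diam Z_\beta$ and
\begin{enumerate}
\item $\mu_Y(\{\delta_A>\delta\})\leq\epsilon$ and $\delta^2S(\beta)\leq\epsilon^2$,
\item every coefficient of $P(s)-(1+s)^\kappa$ has absolute value at most $\epsilon$,
\item $\delta\leq\epsilon D$.
\end{enumerate}
Then \eqref{concl1} and \eqref{concl2} hold.
\end{theorem}

Along (\ref{segment}) these conditions hold with $\epsilon\rightarrow0$, so Theorem \ref{main3} contains the convergence theorem of \cite{STZ} for Ricci-flat metrics. We deduce Theorem \ref{main1} by showing that, for the Deligne class, small fibres force condition (2). In the following two cases that condition is an identity, also for transcendental classes.

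\begin{corollary}\label{cor2}
Let $A$ be any K\"ahler class on $X$, and assume one of the following.
\begin{enumerate}
\item $Y$ is a curve, $H$ is the class of a point, and $b=A^n/(nV)$.
\item $X$ is hyperk\"ahler with Beauville-Bogomolov form $q_X$, $\Phi:X\rightarrow\mathbb{CP}^\kappa$ is a Lagrangian fibration, $H$ is the hyperplane class, and $b=q_X(A)/\big(2q_X(A,\Phi^*H)\big)$.
\end{enumerate}
Let $\beta=bH$, $D\geq\diam Z_\beta$ and $0<\epsilon\leq\epsilon_0(n)$. If $\mu_Y(\{\delta_A>\delta\})\leq\epsilon$, $\delta\leq\epsilon D$ and $(\kappa+1)\delta^2\leq\epsilon^2b$, then \eqref{concl1} and \eqref{concl2} hold.
\end{corollary}

We use no pointwise estimate for $\omega_A$. Instead we show that $\Phi$ is almost a Riemannian submersion in an integral sense. Let $M$ be the horizontal part of $\omega_A$, measured against $\omega_\beta$. The mean of $\tr M^{-1}$ is cohomological, and the main point is a nearly sharp upper bound for the integral of $\tr M$ (Proposition \ref{key}). A closed semipositive form that is Ricci-flat on the fibres would be the natural tool, but the semi-Ricci-flat form need not be semipositive \cite{CGP}. We use a fibrewise twisted K\"ahler-Einstein metric, with twisting at a scale between those of the fibre and the base. Its positivity comes from the computation of Schumacher \cite{Sch}, Berndtsson \cite{Be} and P\u aun \cite{Pa}. Pinching a metric between nearly extremal trace and determinant bounds is an idea from \cite{TWY}. We pass to distances by the segment inequality of Cheeger-Colding \cite{CC}, and we obtain condition (2) from Viehweg's fibre product trick \cite{Vi}, in the spirit of its use in \cite{CP}.

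The exponent in (\ref{concl2}) is not meant to be optimal. We do not know whether the assumption on $a(\beta)$ can be removed, and we prove no analogue for the K\"ahler-Ricci flow.

The paper is organized as follows. Theorem \ref{main3} is proved in section 2 and Theorem \ref{main1} in section 3. Section 4 contains the proofs of Theorem \ref{main2} and of the two corollaries.

\section{Proof of Theorem \ref{main3}}

Throughout the paper, $C,C_0,C_1,\dots$ depend only on $n$, while $C'$ may depend on all the data. We write $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\overline\partial$, and $\Ric(\Omega)=-dd^c\log\Omega$ for a volume form $\Omega$, so that Ricci forms represent $c_1$. We begin with some comparison geometry.

\begin{lemma}\label{comp}
Let $(N,\theta)$ be a compact Ricci-flat K\"ahler manifold of dimension $k\leq n$, with diameter $L$ and normalized volume measure $\mu_N$. For almost every pair $(x,x')$, let $\gamma_{x,x'}$ be the unique minimal geodesic joining them.
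\begin{enumerate}
\item $\mu_N(B(x,r))\geq (r/L)^{2n}$ for $r\leq L$, and $L\leq C\iint d_\theta\,d\mu_Nd\mu_N$.
\item Almost every $\gamma_{x,x'}$ avoids a given proper analytic subset. For every measurable $F\geq0$,
$$\iint\Big(\int_{\gamma_{x,x'}}F\Big)d\mu_Nd\mu_N\leq CL\int F\,d\mu_N .$$
\item For every K\"ahler metric $\tau$ on $N$,
$$\iint d_\tau\,d\mu_Nd\mu_N\leq CL\Big(\frac{[\tau]\cdot[\theta]^{k-1}}{[\theta]^k}\Big)^{1/2}.$$
If $\tau$ is Ricci-flat, the same bound holds for $\diam(N,\tau)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first part of (1) is the Bishop-Gromov inequality. The second follows by considering two balls of radius $L/4$ whose centres are at distance $L$.

The inequality in (2) is \cite[Theorem 2.11]{CC}. Fix $x$ outside the analytic subset. In the injectivity domain of $\exp_x$, the preimage of this subset has real codimension at least two, so the cone over it has measure zero. This proves the rest of (2).

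For (3), apply (2) to $F=(\tr_\theta\tau)^{1/2}$ and use the Cauchy-Schwarz inequality. If $\tau$ is Ricci-flat, its normalized volume measure is again $\mu_N$, and we apply (1) to $\tau$.
\end{proof}

The next lemma will be applied on the fibres. Its second part, a lower bound for Tian's $\alpha$-invariant \cite{Ti}, is needed only in section 3.

\begin{lemma}\label{fibre}
There is $C_0$ such that the following hold. Let $(N,\theta)$ be a compact Ricci-flat K\"ahler manifold of dimension $m\leq n$ and diameter at most $\delta$, and let $\lambda\geq C_0\delta^2$.
\begin{enumerate}
\item For every K\"ahler metric $\sigma\in[\theta]$, the solution of
$$(\sigma+dd^c\rho)^m=e^{\rho/\lambda}\theta^m,\qquad\sigma+dd^c\rho>0,$$
satisfies $\rho\geq-C\delta^2$.
\item For every $\psi\in PSH(N,\theta)$, we have $\int_Ne^{(\sup\psi-\psi)/\lambda}d\mu_N\leq C$.
\end{enumerate}
\end{lemma}

\begin{proof}
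The equation has a unique solution \cite{Au, Y}, which depends smoothly on the data by the implicit function theorem. Let $\tau=\sigma+dd^c\rho$, let $L$ be its diameter, and let $\mu_\tau=e^{\rho/\lambda}\mu_N$ be its normalized volume measure. Then
$$\Ric(\tau)=\lambda^{-1}(\sigma-\tau)\geq-\lambda^{-1}\tau .$$

Assume for the moment that $L^2\leq\lambda$. The Green's function of $\tau$, taken with respect to $\mu_\tau$, is then bounded below by $-CL^2$ \cite[Theorem 3.2]{BM}. Hence
\begin{equation}\label{green}
\sup w\leq\int w\,d\mu_\tau+CL^2\qquad\textnormal{for all smooth } w\in PSH(N,\tau).
\end{equation}
We take $w=-\rho$. Since $\int\rho\,d\mu_\tau\geq0$ by Jensen's inequality, we get
\begin{equation}\label{rholow}
\rho\geq-CL^2,\qquad \mu_\tau\geq C^{-1}\mu_N .
\end{equation}
By Lemma \ref{comp} (3), there is a point $x$ with $\mu_N(B_\tau(x,r))\geq1/2$ for $r=C\delta$. So $\mu_\tau(B_\tau(x,r))\geq C^{-1}$. Choose $x'$ with $R=d_\tau(x,x')\geq L/2$. If $R\geq2r$, the Bishop-Gromov inequality centred at $x'$ gives
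$$C^{-1}\leq\mu_\tau\big(B_\tau(x',R+r)\setminus B_\tau(x',R-r)\big)\leq Cr/R .$$
In either case $L\leq C_1\delta$, where we may take $C_1\geq1$.

Put $C_0=4C_1^2$. We have shown that $L$ never lies in the nonempty interval $(C_1\delta,\sqrt\lambda\,]$. Along the path $(1-t)\theta+t\sigma$, the number $L$ varies continuously, and $L\leq\delta$ at $t=0$. Therefore $L\leq C_1\delta$ at $t=1$, and (\ref{rholow}) gives (1).

For (2), we may assume by regularization \cite{BK} that $\sigma=\theta+dd^c\psi$ is a K\"ahler metric. Let $\varphi=\psi+\rho$, so that $\tau=\theta+dd^c\varphi$. Apply (\ref{green}) to $-\varphi$, and its analogue for $\theta$ to $\varphi$. Together with (\ref{rholow}), this gives
$$\sup\varphi-\inf\varphi\leq\int(\sup\varphi-\varphi)\,d\mu_N+C\int(\varphi-\inf\varphi)\,d\mu_\tau\leq C\delta^2 .$$
By (1) we have $\sup\psi\leq\sup\varphi+C\delta^2$, so $\sup\psi-\psi\leq\rho+C\delta^2$. We conclude since $\int e^{\rho/\lambda}d\mu_N=1$.
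\end{proof}

We return to the fibration, fix K\"ahler classes $A$ and $\beta$, and write $\omega=\omega_A$. For $x\in X_y\subset X^\circ$ and $w\in T^{1,0}_yY$, let $h_x(w)$ be the least value of $\omega(v,\bar v)$ among the lifts $v\in T_x^{1,0}X$ of $w$. It is attained by the lift orthogonal to the fibre. Let $M(x)$ be the positive endomorphism that represents the hermitian form $h_x$ with respect to $\omega_\beta$. Besides $\mu$, we use the probability measure
$$\nu=\frac{\omega^m\wedge\Phi^*\omega_\beta^\kappa}{V\beta^\kappa}.$$
Both measures project to $\mu_Y$, and their conditional measures on $X_y$ are
$$\mu_y=\theta_y^m/V,\qquad\nu_y=(\omega|_{X_y})^m/V .$$
On $X^\circ$ we have
$$(\omega+s\Phi^*\omega_\beta)^n=\binom nm\det(M+s)\,\omega^m\wedge\Phi^*\omega_\beta^\kappa .$$
Products of currents with bounded potentials put no mass on analytic sets. Therefore
\begin{equation}\label{Pint}
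P(s)=\int_X\det(M+s)\,d\nu,\qquad\mu=\frac{\det M}{P(0)}\,\nu .
\end{equation}
In particular, if $p_1$ is the coefficient of $s^{\kappa-1}$ in $P$, then
\begin{equation}\label{traces}
\int_X\tr M\,d\nu=p_1=\frac{\kappa\,A^{m+1}\cdot(\Phi^*\beta)^{\kappa-1}}{(m+1)V\beta^\kappa},\qquad\int_X\tr M^{-1}d\mu=\frac{P'(0)}{P(0)} .
\end{equation}
The following proposition is the key estimate of the paper. It turns the first identity in (\ref{traces}) into an inequality for $\mu$.

\begin{proposition}\label{key}
Let $\delta>0$, $\lambda\geq C_0\delta^2$ and $G=\Phi^{-1}(\{\delta_A\leq\delta\})\subset X^\circ$. Then
$$\int_G\tr M\,d\mu\leq e^{C\delta^2/\lambda}\big(p_1+\kappa\lambda S(\beta)\big).$$
\end{proposition}

\begin{proof}
On every smooth fibre, small or not, we solve
$$(\omega|_{X_y}+dd^c\rho_y)^m=e^{\rho_y/\lambda}\theta_y^m .$$
The solutions form a smooth function $\rho$ on $X^\circ$, and $\rho\geq-C\delta^2$ on $G$ by Lemma \ref{fibre}. So it suffices to prove
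\begin{equation}\label{weighted}
\int_{X^\circ}\tr M\,e^{\rho/\lambda}d\mu\leq p_1+\kappa\lambda S(\beta).
\end{equation}

\noindent{\bf Step 1.} Consider the closed form
$$\tau=\omega+dd^c\rho+\lambda\Phi^*\Ric(\omega_\beta)$$
on $X^\circ$. Its restriction $\tau_y$ to each fibre is a K\"ahler metric, and
$$\tau^m\wedge\Phi^*\omega_\beta^\kappa=V\beta^\kappa e^{\rho/\lambda}\mu .$$
Let $a,b$ index local fibre coordinates. Since $\Ric(\mu)=0$, we obtain
\begin{equation}\label{taueq}
\tau=\omega+\lambda\,dd^c\log\det(\tau_{a\bar b}).
\end{equation}
Fix $w\in T_y^{1,0}Y$. Let $v$ be its lift along $X_y$ that is $\tau$-orthogonal to the fibre, and let $c=\tau(v,\bar v)$. We use the identity \cite{Sch, Be, Pa}
\begin{equation}\label{schum}
\big(\partial\overline\partial\log\det(\tau_{a\bar b})\big)(v,\bar v)=\Delta_{\tau_y}c+|\overline\partial v|^2_{\tau_y}.
\end{equation}
To check it, restrict to a disc tangent to $w$, with coordinate $s$. Choose fibre coordinates so that $\tau_{a\bar b}=\delta_{ab}$ and $\tau_{s\bar b}=\partial_a\tau_{s\bar b}=0$ at a given point. Since $\tau$ is closed, the left side of (\ref{schum}) equals $\sum_a\partial_a\partial_{\bar a}\tau_{s\bar s}$ there. Since $c=\tau_{s\bar s}-\tau^{\bar ba}\tau_{s\bar b}\tau_{a\bar s}$, this is $\Delta_{\tau_y}c+\sum_{a,b}|\partial_{\bar a}\tau_{s\bar b}|^2$.

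Define a closed $(1,1)$-form on $Y^\circ$ by $\zeta=\Phi_*(\tau^{m+1})/((m+1)V)$. Evaluate (\ref{taueq}) on $v$ and integrate over $X_y$ against $\tau_y^m=Ve^{\rho/\lambda}\mu_y$. By (\ref{schum}),
$$\zeta(w,\bar w)=\frac1V\int_{X_y}c\,\tau_y^m\geq\frac1V\int_{X_y}\omega(v,\bar v)\,\tau_y^m\geq\int_{X_y}h_x(w)\,e^{\rho/\lambda}d\mu_y .$$
Hence $\zeta>0$ and
\begin{equation}\label{zetalow}
\int_{X^\circ}\tr M\,e^{\rho/\lambda}d\mu\leq\frac{\kappa}{\beta^\kappa}\int_{Y^\circ}\zeta\wedge\omega_\beta^{\kappa-1}.
\end{equation}

\noindent{\bf Step 2.} We now bound the mass of $\zeta$. Let $\eta=\Phi_*(\omega^{m+1})/((m+1)V)$. Then
$$\zeta=\eta+\lambda\Ric(\omega_\beta)+dd^cE,\qquad E(y)=\frac{1}{(m+1)V}\sum_{j=0}^m\int_{X_y}\rho\,\tau_y^j\wedge\omega^{m-j}.$$
Integration by parts shows that the summands decrease with $j$. By Jensen's inequality,
$$E(y)\leq\int\rho\,d\nu_y\leq\lambda\log\int e^{\rho/\lambda}d\nu_y .$$
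Let $\chi\in\beta$ be a smooth K\"ahler form on $Y$. We have $\omega^m\wedge\Phi^*\chi^\kappa\leq C'\mu$ on $X$, so $\nu_y\leq C'(\omega_\beta^\kappa/\chi^\kappa)(y)\,\mu_y$. As $\int e^{\rho/\lambda}d\mu_y=1$, it follows that
\begin{equation}\label{Eup}
E\leq\lambda\log(\omega_\beta^\kappa/\chi^\kappa)+C'\qquad\textnormal{on }Y^\circ .
\end{equation}

Let $\pi:W\rightarrow Y$ be a K\"ahler resolution that is an isomorphism over $Y_{reg}$, and such that $\Sigma=\pi^{-1}(Y_{sing})$ is a divisor. Let $s_\Sigma$ be a defining section, and fix a hermitian metric on $\mathcal O(\Sigma)$ with curvature $\Theta$. Fix also a smooth volume form $\Omega$ on $W$. For some $l>0$ we have $|s_\Sigma|^{2l}\Omega\leq C'\pi^*\chi^\kappa$. By (\ref{Eup}), the function
$$u=E-\lambda\log(\omega_\beta^\kappa/\Omega)+\lambda l\log|s_\Sigma|^2$$
is bounded above on $Y^\circ$, and on $Y^\circ$
$$\zeta=\eta+\lambda\Ric(\Omega)+\lambda l\Theta+dd^cu .$$
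The form $\eta$ extends to a closed positive current $\tilde\eta$ on $W$, obtained by pushing forward from a modification of $X$ that maps holomorphically to $W$. By (\ref{traces}),
$$[\tilde\eta]\cdot(\pi^*\beta)^{\kappa-1}=p_1\beta^\kappa/\kappa .$$
Near each point of $W$, therefore, $\zeta$ has a potential that is plurisubharmonic on $Y^\circ$ and bounded above. These potentials extend across the analytic set $W\setminus Y^\circ$. They define a closed positive current
$$\tilde\zeta\in[\tilde\eta]+\lambda c_1(W)+\lambda l[\Sigma].$$
Since $\pi^*\omega_\beta$ has bounded potentials, $\tilde\zeta\wedge(\pi^*\omega_\beta)^{\kappa-1}$ is a positive measure whose mass is cohomological. Also $\Sigma\cdot(\pi^*\beta)^{\kappa-1}=0$, because $Y$ is normal. Hence
$$\int_{Y^\circ}\zeta\wedge\omega_\beta^{\kappa-1}\leq\beta^\kappa\Big(\frac{p_1}{\kappa}+\lambda S(\beta)\Big).$$
With (\ref{zetalow}), this proves (\ref{weighted}).
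\end{proof}

Let $\xi_1\leq\dots\leq\xi_\kappa$ be the eigenvalues of $M$, and put
$$p=\xi_1^{-1/2},\qquad q=\xi_\kappa^{1/2}.$$
Then $p$ is the operator norm of $d\Phi$, and $q$ is that of the horizontal lift. We write $\|\cdot\|$ for the total variation norm of a measure.

\begin{proposition}\label{submersion}
Under conditions (1) and (2) of Theorem \ref{main3}, with $\epsilon\leq\epsilon_0(n)$,
$$\int_X(p-1)_+^2\,d\mu\leq C\epsilon,\qquad\int_X(q-1)_+^2\,d\nu\leq C\epsilon,\qquad\|\mu-\nu\|\leq C\epsilon^{1/2}.$$
\end{proposition}

\begin{proof}
We apply Proposition \ref{key} with $\lambda=\delta^2/\epsilon$, so that $\lambda S(\beta)\leq\epsilon$. With (\ref{traces}), this gives
\begin{equation}\label{two}
\int_G\tr M\,d\mu\leq\kappa+C\epsilon,\qquad\int_X\tr M^{-1}d\mu\leq\kappa+C\epsilon .
\end{equation}
Add these inequalities and use $\mu(G)\geq1-\epsilon$. We find
$$\int_G\sum_j\big(\xi_j+\xi_j^{-1}-2\big)\,d\mu+\int_{X\setminus G}\tr M^{-1}d\mu\leq C\epsilon .$$
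For $\xi>0$, the quantity $\xi+\xi^{-1}-2$ dominates both $(\xi^{-1/2}-1)^2$ and $(\log\xi)^2$. The estimate for $p$ follows. By (\ref{Pint}) and $1-t\leq-\log t$, we also get
$$\tfrac12\|\mu-\nu\|=\int_X\Big(1-\frac{P(0)}{\det M}\Big)_+d\mu\leq\epsilon+|\log P(0)|+\int_G\sum_j|\log\xi_j|\,d\mu\leq C\epsilon^{1/2}.$$

It remains to estimate $q$. Let $\alpha=1-\frac1{2\kappa}$. We have
$$(\det M)^{-\alpha}\geq1-\alpha\log\det M\geq1-\alpha(\tr M-\kappa).$$
By the arithmetic-geometric mean inequality, (\ref{Pint}) and (\ref{two}),
$$\int_X\sum_j\xi_j^{1/2}d\nu\geq\kappa P(0)\int_G(\det M)^{-\alpha}d\mu\geq\kappa-C\epsilon .$$
Since $\int\tr M\,d\nu\leq\kappa+\epsilon$, we conclude that $\int\sum_j(\xi_j^{1/2}-1)^2d\nu\leq C\epsilon$.
\end{proof}

We now pass to distances. For a continuous function $F\geq0$ on $Y^\circ$, let $d^F$ be the distance on $Y^\circ$ defined by the metric $(1+F)^2\omega_\beta$. Thus $d^0=d_\beta$. Functions on $Y^\circ$ and on $Y^\circ\times Y^\circ$ will be identified with their pullbacks by $\Phi$.

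\begin{lemma}\label{dist}
Assume conditions (1) and (2) of Theorem \ref{main3}, with $\epsilon\leq\epsilon_0(n)$, and let $L=\diam(X,\omega)$.
\begin{enumerate}
\item For every continuous $F\geq0$ in $L^2(\mu_Y)$,
$$\iint(d^F-d_A)_+\,d\mu\,d\mu\leq CL\Big(\|F\|_{L^1}+\epsilon^{1/2}(1+\|F\|_{L^2})\Big).$$
\item There are continuous functions $F_A\geq0$ on $Y^\circ$ and $e_A\geq0$ on $X^\circ$ such that
$$d_A(x,x')\leq d^{F_A}(x,x')+e_A(x)+e_A(x')\qquad\textnormal{on }X^\circ\times X^\circ,$$
and
$$\|F_A\|_{L^2(\mu_Y)}\leq C\epsilon^{1/2},\qquad\|e_A\|_{L^1(\mu)}\leq C\delta+C\epsilon^{1/2}L .$$
\end{enumerate}
\end{lemma}

\begin{proof}
Almost every minimal geodesic of $\omega$ lies in $X^\circ$. Projecting it to $Y^\circ$ gives
$$d^F(x,x')-d_A(x,x')\leq\int_{\gamma_{x,x'}}\big((1+F)p-1\big)\leq\int_{\gamma_{x,x'}}\big(F+(1+F)(p-1)_+\big).$$
So (1) follows from Lemma \ref{comp} (2) and Proposition \ref{submersion}.

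For (2), we put
$$F_A(y)=\int_{X_y}(q-1)_+\,d\nu_y,\qquad e_A(x)=\int d_A(x,z)\,d\nu_{\Phi(x)}(z).$$
Let $\gamma$ be a smooth path in $Y^\circ$ from $y=\Phi(x)$ to $y'=\Phi(x')$. For $z\in X_y$, let $\gamma_z$ be its lift that starts at $z$ and is $\omega$-orthogonal to the fibres, and let $Tz$ be the endpoint. Since $\omega$ is closed, horizontal transport preserves the restrictions of $\omega$ to the fibres, and hence the measures $\nu_y$. Therefore
$$\int\operatorname{length}(\gamma_z)\,d\nu_y(z)\leq\int_\gamma(1+F_A),\qquad T_*\nu_y=\nu_{y'} .$$
Integrating $d_A(x,x')\leq d_A(x,z)+\operatorname{length}(\gamma_z)+d_A(Tz,x')$ against $\nu_y$ gives the pointwise inequality.

The bound for $F_A$ follows from Proposition \ref{submersion}. If $\delta_A(y)\leq\delta$, then Lemma \ref{comp} (3), applied to $\theta_y$ and $\omega|_{X_y}$, gives $\iint d_A\,d\mu_yd\mu_y\leq C\delta$. Hence
$$\int e_A\,d\mu\leq\int_Y\Big(\iint d_A\,d\mu_yd\mu_y\Big)d\mu_Y+L\|\mu-\nu\|\leq C\delta+\epsilon L+C\epsilon^{1/2}L .$$
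\end{proof}

To compare $d^{F_A}$ with $d_\beta$, we need a segment inequality on the base. In the projective case with $\beta$ rational, $Z_\beta$ is a Ricci limit space by \cite{STZ}. We derive what we need, in general, from Lemma \ref{dist}.

\begin{lemma}\label{base}
The space $Z_\beta$ is compact. Let $D_\beta$ be its diameter.
\begin{enumerate}
\item $\mu_Y(B(y,r))\geq C^{-1}(r/D_\beta)^{2n}$ for all $y\in Z_\beta$ and $r\leq D_\beta$.
\item For every continuous $F\geq0$ on $Y^\circ$ that lies in $L^2(\mu_Y)$,
$$\iint(d^F-d_\beta)\,d\mu_Yd\mu_Y\leq CD_\beta\|F\|_{L^1}.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $A_t=\Phi^*\beta+tA$ for $0<t\leq1$, and let $L_t=\diam(X,\omega_{A_t})$. By Lemma \ref{comp} (3), $L_t\leq C'$. We have
$$\delta_{A_t}=t^{1/2}\delta_A,\qquad P_{A_t,\beta}(s)=t^\kappa P_{A,\beta}\Big(\frac{1+s}{t}\Big)\rightarrow(1+s)^\kappa$$
as $t\rightarrow0$. So $A_t$ satisfies conditions (1) and (2) of Theorem \ref{main3} with $\delta=t^{1/4}$ and some $\epsilon_t\rightarrow0$. We claim that
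\begin{equation}\label{L1conv}
d_{A_t}\rightarrow d_\beta\qquad\textnormal{in }L^1(\mu\times\mu).
\end{equation}

By Lemma \ref{dist} (1) with $F=0$, we have $(d_\beta-d_{A_t})_+\rightarrow0$ in $L^1$. For the other direction, let $F_t=F_{A_t}$, which tends to $0$ in $L^2(\mu_Y)$. Given $y,y'\in Y^\circ$ and $\varepsilon>0$, join $y$ to $y'$ by a smooth path in $Y^\circ$ of length less than $d_\beta(y,y')+\varepsilon$. Using the exponential map along it, we extend this path to a smooth family of paths from $z$ to $z'$, for $(z,z')$ near $(y,y')$, such that evaluation at each time is a submersion in $(z,z')$. By Fubini's theorem, the integral of $F_t$ along these paths tends to $0$ in $L^1$ near $(y,y')$. It follows that $d^{F_t}\rightarrow d_\beta$ in measure. By Lemma \ref{dist} (2), $(d_{A_t}-d_\beta)_+\rightarrow0$ in measure. These functions are uniformly bounded, so (\ref{L1conv}) holds.

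By (\ref{L1conv}) and the continuity of $d_\beta$, the diameter $D_\beta$ is finite. By (\ref{L1conv}) and Lemma \ref{comp} (1), $\limsup L_t\leq CD_\beta$. Along a subsequence, $d_{A_t}(x,\cdot)\rightarrow d_\beta(x,\cdot)$ almost everywhere for almost every $x$. The volume bound of Lemma \ref{comp} (1) thus passes to the limit for a dense set of centres, and then for all centres after enlarging $C$. This proves (1), and shows that $Z_\beta$ is totally bounded. Finally, (2) follows by letting $t\rightarrow0$ in Lemma \ref{dist} (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Let $L=\diam(X,\omega)$. We combine Lemma \ref{dist} (1) for $F=0$, Lemma \ref{dist} (2), and Lemma \ref{base} (2) for $F=F_A$. Since $\delta\leq\epsilon D$, we obtain
$$\iint|d_A-d_\beta|\,d\mu\,d\mu\leq C\epsilon^{1/2}(L+D).$$
By Lemma \ref{comp} (1), this gives $L\leq CD+C\epsilon^{1/2}L$. Hence $L\leq CD$ if $\epsilon_0$ is small, and (\ref{concl1}) follows.

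Let $r=\epsilon^{1/(8n+2)}$, so that $\epsilon^{1/2}=r^{4n+1}$, and let
$$U=\Big\{x\in X^\circ ~\Big|~ \int|d_A(x,z)-d_\beta(x,z)|\,d\mu(z)\leq r^{2n+1}D\Big\}.$$
By (\ref{concl1}), $\mu(X\setminus U)\leq Cr^{2n}$. By Lemma \ref{comp} (1) and Lemma \ref{base} (1), $U$ is $CrD$-dense in $X$ and $\Phi(U)$ is $CrD$-dense in $Z_\beta$.

Let $x,x'\in U$. The ball $B_\omega(x,rD)$ has measure at least $C^{-1}r^{2n}$, so it contains a point $z\in X^\circ$ with
$$|d_A(x,z)-d_\beta(x,z)|+|d_A(x',z)-d_\beta(x',z)|\leq CrD .$$
Then $d_\beta(x,z)\leq CrD$, and the triangle inequality gives $|d_A(x,x')-d_\beta(x,x')|\leq CrD$. So $\Phi|_U$ is a $CrD$-Gromov-Hausdorff approximation, which proves (\ref{concl2}).
\end{proof}

\section{Proof of Theorem \ref{main1}}

In this section $X$ and $Y$ are projective and $\Phi$ is equidimensional. Then $\Phi$ is flat over $Y_{reg}$, and the preimage of a closed subset of codimension at least two has codimension at least two. So Weil divisors on $Y$ can be pulled back to $X$, and sections of line bundles on $X$ extend across such preimages. We also recall that $K_X$ is torsion.

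\begin{lemma}\label{ample}
For a real ample class $A$, the class $\beta(A)$ is $\mathbb R$-Cartier and ample. Its numerical class depends continuously on that of $A$, and $\beta(A+\Phi^*H)=\beta(A)+H$.
\end{lemma}

\begin{proof}
Let $H_0,\dots,H_m$ be very ample on $X$. For any $y\in Y$, general members of the systems $|H_j|$ have no common point on the $m$-dimensional fibre over $y$. So the Weil divisor class $\Phi_*(H_0\cdots H_m)$ has an effective representative that avoids $y$. It is therefore Cartier and base point free. By multilinearity, $\Phi_*(A_0\cdots A_m)$ is $\mathbb R$-Cartier and nef for real ample divisors $A_j$. Adding arbitrary multiples of a numerically trivial divisor to one factor shows that its numerical class depends only on those of the $A_j$. The last identity is the projection formula. Applying it to $A-\Phi^*H$, with $H$ ample and small, shows that $\beta(A)$ is ample.
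\end{proof}

We will use the following weak positivity theorem \cite[Theorem 4.13]{Ca}, \cite[Theorem 1.1]{Fu}. The version below follows from the one for log canonical pairs by passing to a log resolution and discarding the vertical part of the boundary.

\begin{lemma}\label{wp}
Let $g:Z\rightarrow W$ be a surjective morphism of projective manifolds with connected fibres. Let $\Delta$ be an effective $\mathbb Q$-divisor such that $(Z,\Delta)$ is klt over a dense Zariski open subset of $W$. For sufficiently divisible $N$, let $\mathcal G=g_*\mathcal O(N(K_{Z/W}+\Delta))$, and let $H_W$ be ample on $W$. Then for every $j\geq1$ there is $l\geq1$ such that $(S^{jl}\mathcal G)^{**}\otimes\mathcal O(lH_W)$ is generated by global sections at the generic point.
\end{lemma}

\begin{proposition}\label{lower}
Let $A$ be a real ample class and $\beta=\beta(A)$. If $\delta_A(y)\leq\delta$ for some $y\in Y^\circ$, then for all $s\geq0$,
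$$P_{A,\beta}(s)\geq\big(1+s-C\delta^2a(\beta)\big)_+^\kappa .$$
\end{proposition}

\begin{proof}
The diameter $\delta_A(y)$ is continuous in $(A,y)$, the polynomial $P_{A,\beta(A)}$ is continuous in $A$, and $a(\beta)$ is upper semicontinuous on the ample cone. The statement is also invariant under scaling. So we may assume that $A=c_1(\mathcal L)$ for an ample line bundle $\mathcal L$, and that $\delta_A<2\delta$ on a nonempty Euclidean open set $U\subset Y^\circ$. We fix a rational number $\lambda\in[4C_0\delta^2,5C_0\delta^2]$.

\noindent{\bf Step 1.} For large $k$, the sheaf $\mathcal F=\Phi_*\mathcal L^k$ is locally free on $Y_{reg}$ and commutes with base change there. Let $r$ be its rank. By the Grothendieck-Riemann-Roch theorem over $Y_{reg}$,
\begin{equation}\label{grr}
\frac{1}{kr}\det\mathcal F=\beta+O(1/k),
\end{equation}
where the error is a combination of finitely many fixed Weil divisor classes with coefficients $O(1/k)$.

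Let $X^{(r)}$ be the $r$-fold fibre product of $\Phi^{-1}(Y_{reg})$ over $Y_{reg}$. It is flat over $Y_{reg}$, reduced, irreducible and Gorenstein, and its relative dualizing sheaf is the tensor product of those of the factors. If $s_1,\dots,s_r$ is a local frame of $\mathcal F$, then $\det(s_i(x_j))$ defines an effective Cartier divisor
$$\Gamma\sim k\sum_{j=1}^r pr_j^*\mathcal L-\det\mathcal F$$
on $X^{(r)}$, where we omit the pullback from $Y$.

We claim that $(X_y^r,\frac1{k\lambda}\Gamma)$ is klt for $y\in U$. Give $\mathcal L|_{X_y}$ a metric with curvature $\theta_y$, and put
$$\psi_r=\frac1k\log|\det(s_i(x_j))|^2,\qquad\psi_{j-1}(x_1,\dots,x_{j-1})=\sup_{x_j}\psi_j(x_1,\dots,x_j).$$
In each variable, $\psi_j$ is either $\theta_y$-plurisubharmonic or identically $-\infty$, and $\psi_0$ is a finite constant. By Lemma \ref{fibre} (2),
$$\int_{X_y}e^{-\psi_j/\lambda}d\mu_y(x_j)\leq Ce^{-\psi_{j-1}/\lambda}.$$
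So $e^{-\psi_r/\lambda}$ is integrable, which is the claim. Since $U$ is Zariski dense, generic smoothness on a log resolution shows that $(X^{(r)},\frac1{k\lambda}\Gamma)$ is klt over a dense Zariski open subset of $Y^\circ$.

\noindent{\bf Step 2.} Let $\pi:W\rightarrow Y$ be a projective resolution that is an isomorphism over $Y_{reg}$. Choose a projective manifold $Z$ with a morphism $g:Z\rightarrow W$, such that $g^{-1}(Y_{reg})$ is a resolution of $X^{(r)}$ that is an isomorphism over $Y^\circ$. Let $\Delta$ be the closure of the pullback of $\frac1{k\lambda}\Gamma$. On a general fibre, $N(K_{Z/W}+\Delta)$ is base point free for sufficiently divisible $N$. By Lemma \ref{wp}, for every $j$ there are $l$ and sections of
$$jlN(K_{Z/W}+\Delta)+l\,g^*H_W$$
with no common zero on a general fibre. They are defined over the open set $Y_1\subset Y_{reg}$ where $\mathcal G$ is locally free, whose complement in $Y$ has codimension at least two.

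These sections descend to $X^{(r)}$ over $Y_1$. Indeed, a pluricanonical form on the resolution gives one on the normalization. The canonical divisor of the normalization is the pullback of that of $X^{(r)}$ minus the conductor, so the trace map gives a section of the same power of the dualizing sheaf of $X^{(r)}$. Nothing changes over $Y^\circ$.

We now restrict the sections to the diagonal and extend them to $X$. Recall that $K_{X/Y}\sim_{\mathbb Q}-\Phi^*K_Y$. After dividing by $jlNr/\lambda$, we find that a multiple of
$$\mathcal L-\Phi^*R,\qquad R=\lambda K_Y+\frac1{kr}\det\mathcal F-\frac{\lambda}{jNr}\pi_*H_W,$$
has a base locus that does not dominate $Y$.

Let $t>\lambda a(\beta)$ be rational. By (\ref{grr}) and the ampleness of $\beta$, the divisor $R-(1-t)\beta$ is $\mathbb Q$-linearly equivalent to an effective one if $k$, and then $j$, are large. Hence a multiple of
$$B=\mathcal L-(1-t)\Phi^*\beta$$
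also has a base locus that does not dominate $Y$.

\noindent{\bf Step 3.} On a resolution of this base locus, the pullback of $B$ is the sum of a nef $\mathbb Q$-divisor $B'$ and an effective vertical one. In particular, $B'$ has volume $V$ on a general fibre. If $1+s>t$, the monotonicity of volume gives
$$(A+s\Phi^*\beta)^n\geq\big(B'+(1+s-t)\Phi^*\beta\big)^n\geq\binom nmV\beta^\kappa(1+s-t)^\kappa .$$
We conclude by letting $t$ decrease to $\lambda a(\beta)$.
\end{proof}

The matching upper bound comes from Proposition \ref{key}.

\begin{proposition}\label{power}
Let $A$ be a real ample class, $\beta=\beta(A)$ and $\epsilon\leq\epsilon_0(n)$. If $\mu_Y(\{\delta_A>\delta\})\leq\epsilon$ and $\delta^2a(\beta)\leq\epsilon^2$, then every coefficient of $P_{A,\beta}(s)-(1+s)^\kappa$ has absolute value at most $C\epsilon$.
\end{proposition}

\begin{proof}
Intersecting effective divisors $K_Y+a\beta$ with $\beta^{\kappa-1}$ gives
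\begin{equation}\label{Sa}
S(\beta)\leq a(\beta).
\end{equation}
Write $P=P_{A,\beta}$. By (\ref{deligne}) and (\ref{traces}), its coefficient $p_1$ equals $\kappa$.

For $s\in[0,1]$, consider the pair of classes $(A+s\Phi^*\beta,\beta)$, and let $M_s$ and $\nu_s$ be the associated objects from section 2. The fibre metrics, the measure $\mu$ and the set $G$ are the same as for $A$. The polynomial of this pair is $P(s+\cdot)$, whose subleading coefficient is $\kappa(1+s)$. Proposition \ref{key} with $\lambda=\delta^2/\epsilon$ gives
$$\int_G\tr M_s\,d\mu\leq\kappa(1+s)+C\epsilon .$$
On the other hand, $\nu_s(G)=\mu(G)$ because $G$ is a union of fibres. By (\ref{Pint}), the arithmetic-geometric mean inequality and Jensen's inequality,
$$\int_G\tr M_s\,d\mu\geq\kappa P(s)^{1/\kappa}\int_G\Big(\frac{d\nu_s}{d\mu}\Big)^{-1/\kappa}d\mu\geq\kappa P(s)^{1/\kappa}(1-\epsilon).$$
Together with Proposition \ref{lower}, this shows that $|P(s)-(1+s)^\kappa|\leq C\epsilon$ on $[0,1]$. The proposition follows, since $P$ has degree less than $n$.
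\end{proof}

Under the hypotheses of Theorem \ref{main1}, Proposition \ref{power} and (\ref{Sa}) show that the three conditions of Theorem \ref{main3} hold with $C\epsilon$ in place of $\epsilon$. After decreasing $\epsilon_0$, this proves Theorem \ref{main1}.

\section{Proof of Theorem \ref{main2} and the corollaries}

\begin{proof}[Proof of Theorem \ref{main2}]
Fix an ample class $A_0$. By Lemma \ref{comp} (3), for every $y\in Y^\circ$,
$$\delta_{A_i}(y)^2\leq C\,\delta_{A_0}(y)^2\,\frac{A_i\cdot A_0^{m-1}\cdot X_y}{A_0^m\cdot X_y}\rightarrow0 .$$
So there are $\epsilon_i\rightarrow0$ with $\mu_Y(\{\delta_{A_i}>\epsilon_i^2\})\leq\epsilon_i$. We take $\delta_i=\epsilon_i^2$ and write $\beta_i=\beta(A_i)$.

Suppose that $\beta_i$ converges to an ample class $\beta$. Then $a(\beta_i)$ is bounded, and Proposition \ref{power} gives $P_{A_i,\beta_i}\rightarrow(1+s)^\kappa$. For some $t_i\rightarrow0$, the classes $\beta_i-(1-t_i)\beta$ and $(1+t_i)\beta-\beta_i$ are nef. Intersection numbers of nef classes are monotone, so $P_{A_i,\beta}\rightarrow(1+s)^\kappa$ as well. Theorem \ref{main3}, applied with the fixed class $\beta$, proves (1).

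Suppose that $\beta_i\rightarrow0$. Let $H$ be ample on $Y$, let $t>0$, and put $A_i'=A_i+t\Phi^*H$. Then $\beta(A_i')\rightarrow tH$, so $\diam(X,\omega_{A_i'})\rightarrow\sqrt t\diam Z_H$ by (1). Since $A_i\cdot(A_i')^{n-1}\leq(A_i')^n$, Lemma \ref{comp} (3) gives
$$\limsup_{i\rightarrow\infty}\diam(X,\omega_{A_i})\leq C\sqrt t\diam Z_H .$$
Letting $t\rightarrow0$ proves (2).

In the situation of (3), if $b_i\rightarrow b<\infty$ along a subsequence, then the limit along that subsequence is $(Z_H,\sqrt b\,d_H)$ by (1) and (2). If $b_i\rightarrow\infty$ along a subsequence, then (1) applied to $A_i/b_i$ shows that the diameters tend to infinity. Different values of $b$ give different diameters, and (3) follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Choose $\epsilon_i\rightarrow0$ such that $(1+a(\beta_i))\delta_{A_i}^2\leq\epsilon_i^2$ outside a set of $\mu_{Y_i}$-measure at most $\epsilon_i$. Then apply Theorem \ref{main1} with $D=1$ and $\delta=\epsilon_i(1+a(\beta_i))^{-1/2}$.
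\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
In the first case,
$$P(s)=s+\frac{A^n}{nVb}=1+s,\qquad S(\beta)\leq\frac2b .$$
In the second case, $n=2\kappa$ and $q_X(\Phi^*H)=0$. The Fujiki relation, with Fujiki constant $c_X$, gives
$$(A+s\Phi^*\beta)^{2\kappa}=c_X\big(q_X(A)+2sb\,q_X(A,\Phi^*H)\big)^\kappa=c_X\,q_X(A)^\kappa(1+s)^\kappa .$$
Since $P$ is monic, $P(s)=(1+s)^\kappa$. Also $S(\beta)=(\kappa+1)/b$. In both cases the corollary follows from Theorem \ref{main3}.
\end{proof}

\end{document}
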